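\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbf{F}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\tp}{{}^{t}}
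\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\crt}{cr}
\DeclareMathOperator{\diag}{diag}

\title{Higher modularity and the Fourier transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Logan and Weinstein proved that a nonisotrivial elliptic curve over $\F_q(z)$ with tame fibers and conductor of degree 4 is 2-modular. We extend their theorem from elliptic curves to motives of arbitrary rank. Our main theorem says that higher modularity is preserved by the Fourier transform, by twists and by middle convolution, with no condition on $q$, the rank or the ramification. It follows that the tameness hypothesis can be removed, and that each of these curves generates 2-modular motives of unbounded rank. We also obtain modularity with any even number of legs for a family of hyperelliptic curves in every genus and, after an extension of constants, for Katz's motives attached to tame rigid local systems. The proof rests on an explicit Fourier duality between spaces of shtukas of different ranks.
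\end{abstract}

\tableofcontents

\section{Introduction}

Let $K=\F_q(z)$, and let $\ell$ be a prime not dividing $q$. We study algebraic correspondences between varieties over $K$ and stacks of shtukas on $\PP^1$.

\subsection{Higher modularity of elliptic curves}

Let $E/K$ be a nonisotrivial elliptic curve of conductor $N$. Logan and Weinstein \cite{LW} call $E$ \emph{$r$-modular} if an algebraic correspondence maps the middle cohomology of the stack of $r$-legged $\PGL_2$-shtukas of level $\Gamma_0(N)$ onto $H^1(E)^{\boxtimes r}$. For $r=1$ this is the parametrization of $E$ by a Drinfeld modular curve. For $r>1$ the correspondence has codimension greater than one, and no general existence theorem applies. Using K3 surfaces, they prove the following.

\begin{thm}[\cite{LW}]\label{ThmLW}
If $\deg N=4$ and all fibers of $E$ are tame, then $E$ is 2-modular.
\end{thm}

They also show that the Legendre curve is 3-modular. We will see that Theorem \ref{ThmLW} is the rank two case of a result valid in unbounded rank.

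\subsection{Stacks of shtukas, and modularity in higher rank}

Fix $r\geq 1$, and let $\eta$ be the generic point of $\A^{2r}$, with coordinates $x_1,y_1,\dots,x_r,y_r$. For an effective divisor $D\subset\PP^1$, the stack $\Sht_{n,D}^{2r}$ classifies chains of rank $n$ vector bundles
\[
\cF_0\supset\cF_1'\subset\cF_1\supset\cdots\supset\cF_r'\subset\cF_r\cong\Fr^*\cF_0
\]
with a full level structure along $D$. Here $\cF_{j-1}/\cF_j'$ and $\cF_j/\cF_j'$ are line bundles on the graphs of the legs $x_j$ and $y_j$. This stack is smooth of relative dimension $2r(n-1)$ over $(\PP^1\smallsetminus D)^{2r}$. Put
\[
H_D=H_c^{2r(n-1)}\bigl((\Sht_{n,D}^{2r})_{\overline\eta},\Ql\bigr)(r(n-1)).
\]

Let $Y/K$ be a smooth variety, not necessarily proper. Write $Y^{2r}$ for the product over $\eta$ of the $2r$ copies of $Y$ obtained by substituting the legs for $z$. An algebraic cycle $Z$ on $(\Sht_{n,D}^{2r})_\eta\times Y^{2r}$ induces a map
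\[
p_Z\colon H_D\to H^*(Y^{2r}_{\overline\eta},\Ql).
\]
Throughout, $\sigma$ is a geometrically irreducible $\ell$-adic representation of $\Gal(\overline K/K)$ of dimension $n$, unramified almost everywhere, and
\[
\Sigma=(\sigma\boxtimes\sigma^\vee)^{\boxtimes r}.
\]
Unless we say otherwise, representations are compared after restriction to the geometric Galois group.

\begin{defn}\label{DefMod}
The pair $(Y,\sigma)$ is \emph{$2r$-modular} if, for some $D$, there is a cycle $Z$ on $(\Sht_{n,D}^{2r})_\eta\times Y^{2r}$ such that $\Sigma$ is a constituent of the image of $p_Z$.
\end{defn}

\begin{rmk}
For $(E,H^1(E))$ the cycle can always be taken on the stack of $\PGL_2$-shtukas of level $\Gamma_0(N)$ (Proposition \ref{PropLevel}), so we recover the notion of \cite{LW}. The definition in \cite[\S1.2]{LW} also asks that $Z$ be proper over the base. The correspondences constructed there come from graphs of rational maps on a non-proper stack, and we impose no such condition.
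\end{rmk}

The conjecture of Logan and Weinstein has the following natural extension.

\begin{conj}\label{Conj}
If $Y/K$ is smooth and projective and $\sigma$ occurs in $H^*(Y_{\overline K},\Ql)$, then $(Y,\sigma)$ is $2r$-modular for every $r$.
\end{conj}

Fix a nontrivial additive character $\psi$ of $\F_q$. Let $\hat\sigma$ be the generic fiber of the Fourier--Deligne transform of the middle extension of $\sigma$ to $\A^1$. It is geometrically irreducible or zero \cite{Lau}. Let $N_f$ be the part of the conductor of $\sigma$ away from $\infty$, and let $\lambda_1,\dots,\lambda_n$ be the slopes of $\sigma$ at $\infty$. The Euler characteristic formula gives
\begin{equation}\label{EqRank}
\dim\hat\sigma=\deg N_f+\mu,\qquad \mu=\sum_i\max(\lambda_i-1,0).
\end{equation}
For a nontrivial character $\chi$ of $\F_q^\times$, the middle convolution $\MC_\chi\sigma$ is obtained by twisting $\hat\sigma$ by the Kummer sheaf of $\chi^{-1}$ and applying the inverse Fourier transform \cite[\S2.10]{Ka96}. We write $w$ for the new coordinate and identify $\F_q(w)$ with $K$.

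\begin{thm}\label{ThmMain}
Let $(Y,\sigma)$ be $2r$-modular, and let $z\colon\cY\to\A^1$ be a smooth morphism with generic fiber $Y$. Then the following pairs are $2r$-modular, provided that the representation is nonzero.
\begin{enumerate}
\item The pair $(\hat Y,\hat\sigma)$, where $\hat Y=\{(p,u)\in\cY\times\A^1: u^q-u=w\,z(p)\}$.
\item The pair $(Y\times\Spec K_\chi,\sigma\otimes\chi)$, where $\chi$ is a character of $\Gal(\overline K/K)$ of finite order and $K_\chi$ is the field that it cuts out.
\item The pair $(Y^\chi,\MC_\chi\sigma)$, where $\chi$ is a character of $\F_q^\times$ of order $k>1$ and $Y^\chi=\{(p,u)\in\cY\times\Gm: u^k=w-z(p)\}$.
\end{enumerate}
\end{thm}

Modularity is also clearly preserved by automorphisms of $\PP^1$. We say that a pair is \emph{derived} from $(Y,\sigma)$ if it is reached by finitely many of these four operations. The first consequence strengthens Theorem \ref{ThmLW}.

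\begin{thm}\label{ThmElliptic}
Let $E/K$ be any nonisotrivial elliptic curve with conductor of degree 4. Then $E$ is 2-modular, and so is every pair derived from $(E,H^1(E))$. If $E$ has a wild fiber, all of these pairs are $2r$-modular for every $r$.
\end{thm}

By \eqref{EqRank}, the derived pairs have unbounded rank. For $q$ odd, they include the motives $H^1(\PP^1,\cdot)$ attached to the quadratic twists of $E$ by $f(z)(w-z)$, for any nonzero polynomial $f$. These lie in the $H^2$ of families of elliptic surfaces of arbitrarily large geometric genus.

Starting instead from the trivial representation, we obtain any even number of legs.

\begin{thm}\label{ThmRigid}
\begin{enumerate}
\item Let $q$ be odd and let $f\in\F_q[x]$ be squarefree of degree $2g\geq2$. Let $C/K$ be the smooth projective curve $y^2=f(x)(z-x)$, of genus $g$. For every $r$, an algebraic correspondence maps the middle cohomology of the stack of $2r$-legged $\PGL_{2g}$-shtukas of level $\Gamma_0(N)$ onto $H^1(C)^{\boxtimes 2r}$. Here $N$ is the conductor of $H^1(C)$.
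\item Let $\sigma$ be tame and cohomologically rigid. Replace $\F_q$ by a finite extension over which the steps of Katz's algorithm for $\sigma$ are defined, and let $Y$ be the variety produced by these steps. Then $(Y,\sigma)$ is $2r$-modular for every $r$.
\end{enumerate}
\end{thm}

\subsection{Relation to the Tate conjecture, and to earlier work}

The representation $\Sigma$ occurs in $H_D$ for large $D$ \cite{LLa,LZ}, so Conjecture \ref{Conj} is what the Tate conjecture suggests. For the curves of Theorem \ref{ThmRigid}(1) we prove the whole of this prediction: at every level, all equivariant maps $H_D\to H^1(C)^{\boxtimes2r}$ are spanned by cycles (Proposition \ref{PropLevel}).

We do not prove Conjecture \ref{Conj} in general. Our operations preserve Katz's index of rigidity, so they cannot reach every $\sigma$ from the cases above. We treat only even numbers of legs and only the base curve $\PP^1$. The tame case of Theorem \ref{ThmElliptic} takes Theorem \ref{ThmLW} as its starting point; our other results are independent of \cite{LW}.

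Explicit equations for rank two shtukas on $\PP^1$ appear in \cite{dF,LW}. Katz showed that tame rigid local systems with quasi-unipotent local monodromy are motivic \cite{Ka96}. Hecke eigensheaves for rigid local systems are studied in \cite{HNY,KY,Fa}. Our duality is an analogue for shtukas of Harnad duality \cite{AHH,Ha}, whose link with middle convolution is explained in \cite{Ya}. A Fourier transform relating Hecke operators to the $Q$-operators of a dual integrable system appears in \cite{JL}.

\subsection{Strategy of proof}

Where the bundles $\cF_j$ are trivial, each step of a shtuka is a matrix $1+vv^*/(z-y)$. A level structure on a single row of the bundle is then an $m\times n$ matrix $F$, which changes at each step by a matrix of rank at most one. The remaining equations are linear in $(v,y)$. We impose them with Lagrange multipliers and take the Fourier transform in the legs. Summing in the opposite order produces the equations of rank $m$ shtukas, with level structure $\tp F$ (Theorem \ref{ThmDuality}). This identity holds for motives, so it transports algebraic cycles.

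To use it, we must move a given cycle to a level structure of this kind with $m=\dim\hat\sigma$, without losing $\Sigma$ on restriction to trivial bundles. Fusing the legs attaches a cusp form to the cycle (Proposition \ref{PropCoh}). Hecke operators then let us choose this cusp form freely within its automorphic representation. The correct choice at $\infty$ comes from the local Rankin--Selberg functional equation (Lemma \ref{LemWhit}).

\section{The stacks of shtukas for $\GL_n$}

In this section we fix our conventions on motives, describe the equivariant maps $H_D\to\Sigma$, and write down equations for an open subset of $\Sht_{n,D}^{2r}$.

\subsection{Motives and exponential sums}

We use constructible motives with coefficients in $\overline\Q\subset\Ql$, with their six operations \cite{CD19}, their $\ell$-adic realization \cite{CD16}, and the K\"unneth formulas over a field \cite{JY}. Write $\tw j=(j)[2j]$. For $f\colon T\to S$, put $h(T)=f_*\mathbf 1$ and $h_c(T,M)=f_!M$, and abbreviate $h_c(T)=h_c(T,\mathbf 1)$. The base $S$ will be an affine space or its generic point. If $T\to S$ is smooth and $V\to S$ is separated of finite type, adjunction and purity give
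\begin{equation}\label{EqChow}
\bigoplus_j\Hom\bigl(h_c(V),h(T)\tw j\bigr)=\CH_*(V\times_ST)\otimes\overline\Q.
\end{equation}
Call a motive \emph{good} if it is a direct summand of some $h(T)$ with $T\to S$ smooth. External products of good motives are good. Since we can take Zariski closures in \eqref{EqChow}, a morphism from $h_c(V)$ to a twist of a good motive extends from the generic point to all of $S$. It also extends from an open subset of $V$ to $V$.

For a function $f$, let $\cL(f)$ be the $\psi$-part of the motive of the cover $u^q-u=f$. Let $p\colon V\to V_0$ be a vector bundle of rank $k$, let $f$ be a function on $V_0$, and let $l$ be a fiberwise linear function on $V$. Then
\begin{equation}\label{EqLagrange}
p_!\cL(f+l)\cong i_*\cL(f)\tw{-k},
\end{equation}
where $i$ is the inclusion of the locus in $V_0$ over which $l$ vanishes. This follows from localization, because translations act trivially on $h_c(\A^1)$.

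Define $\FT_\psi M=p_{2!}(p_1^*M\otimes\cL(zw))$ for a motive $M$ on $\A^1$. By \eqref{EqLagrange} we have $\FT_{\psi^{-1}}\FT_\psi=\tw{-1}$. The right adjoint of an equivalence is its inverse, so we may replace $p_{2!}$ by $p_{2*}$ in the definition. In particular $\FT_{\psi^{\pm1}}h(\cY)$ is a summand of the motive of the smooth $\A^1_w$-scheme $u^q-u=w\,z(p)$. Thus the Fourier transform of a good motive is good.

\subsection{Cohomology of stacks of shtukas}

From now on $D$ contains $\infty$ and the ramified places of $\sigma$, and $U=\PP^1\smallsetminus D$. Let $\Xi\subset\mathbb A_K^\times$ be generated by an idele of degree one. Dividing $\Sht_{n,D}^{2r}$ by $\Xi$ only identifies components of different degrees. This does not affect Definition \ref{DefMod}, and we do it without changing notation. Let $C_D$ be the space of finitely supported functions on $\GL_n(K)\backslash\GL_n(\mathbb A_K)/\Xi$ of level $D$. Let $\Gamma$ be the Weil group of $U$, with geometric subgroup $\Gamma^0$. We need three known facts.

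\begin{enumerate}
\item[(a)] The cohomology sheaf $\mathcal H_D$ on $U^{2r}$ with generic stalk $H_D$ is ind-lisse, and its monodromy extends to an action of $\Gamma^{2r}$ \cite{Xb}. We use this to identify $H_D$ with a stalk on the diagonal.
\item[(b)] There is a creation operator $\crt\colon C_D\to H_D$, compatible with Hecke operators at all places and with change of level \cite{VLa}. Concretely, when $x_j=y_j$, the chains in which all $\cF_j$ equal a given $\F_q$-rational bundle with level structure are parametrized by $(\PP^{n-1})^r$. Up to a fixed nonzero scalar, $\crt$ sends the indicator function of a point without automorphisms to the class of this subvariety.
\item[(c)] Let $\cR$ be the coordinate ring of the $\Ql$-scheme of homomorphisms from the abstract group $\Gamma$ to $\GL_n$, with universal homomorphism $\rho$. There is a $\GL_n$-equivariant $\cR$-module $\mathfrak A$ such that
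\[
C_D=\mathfrak A^{\GL_n},\qquad H_D=(\mathfrak A\otimes M_n^{\otimes r})^{\GL_n},\qquad \crt(h)=h\otimes1^{\otimes r}.
\]
The legs $(x_j,y_j)$ act on the $j$th matrix factor by $X\mapsto\rho(\gamma)X\rho(\gamma')^{-1}$. The coefficients of the characteristic polynomial of $\rho(\Fr_v)$ act on $C_D$ by the Hecke operators at $v\in U$. This is Drinfeld's construction; see \cite[\S6]{LZ}, and \cite{Xa}, \cite[\S4.7]{Zhu} for the passage from cuspidal to compactly supported cohomology.
\end{enumerate}

Identify $\Sigma$ with $\End(\sigma)^{\otimes r}$, and consider the representation
\[
\cT_\sigma=\varinjlim_D\Hom_{(\Gamma^0)^{2r}}(H_D,\Sigma)
\]
of $\GL_n(\mathbb A_K)$. For $\lambda\in\cT_\sigma$, Schur's lemma shows that $\lambda(\crt h)$ is a multiple of $1^{\otimes r}$. We obtain a linear form on $C_D$, that is, a function $\phi_\lambda$ on $\GL_n(K)\backslash\GL_n(\mathbb A_K)/\Xi$.

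\begin{prop}\label{PropCoh}
The map $\lambda\mapsto\phi_\lambda$ is injective. Its image lies in the sum of the cuspidal representations whose Langlands parameters are twists $\sigma\otimes\alpha^{\deg}$.
\end{prop}

With another normalization of the Langlands correspondence $\sigma^\vee$ would appear here. This does not matter below, since $\sigma$ and $\sigma^\vee$ have the same conductor and slopes.

\begin{proof}
Let $I\subset\cR^{\GL_n}$ be the ideal generated by $\tr\rho(\gamma)-\tr\sigma(\gamma)$ for $\gamma\in\Gamma^0$. We first show that $\lambda$ kills $IH_D$, using an identity of Razmyslov. The Capelli polynomial
\[
\sum_{\pi\in S_{n^2}}\operatorname{sgn}(\pi)\,Y_0X_{\pi(1)}Y_1\cdots X_{\pi(n^2)}Y_{n^2}
\]
takes every matrix unit as a value on $M_n$. The group algebra $\Ql[\Gamma^0]$ surjects onto $\End\sigma$, so some sum $c\in\Ql[\Gamma^0]$ of values of this polynomial has $\sigma(c)=1$. Define $c_\gamma$ by replacing $X_i$ with $\gamma X_i$, summing over $i$, and dividing by $n$. The polynomial is alternating in the $n^2$ variables $X_i$, and left multiplication by $\rho(\gamma)$ on $M_n$ has trace $n\tr\rho(\gamma)$. Hence $\rho(c_\gamma)=\tr\rho(\gamma)\,\rho(c)$, and likewise $\sigma(c_\gamma)=\tr\sigma(\gamma)$. Acting through the first leg, we find
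\[
\lambda(\tr\rho(\gamma)\,h)=\lambda(c\,\tr\rho(\gamma)\,h)=\lambda(c_\gamma h)=\tr\sigma(\gamma)\,\lambda(h).
\]

Next choose $\gamma_1,\dots,\gamma_{n^2}\in\Gamma^0$ whose images form a basis of $\End\sigma$. Let $\delta$ be the determinant of the matrix $(\tr\rho(\gamma_i\gamma_j))$, with cofactors $\delta_{ij}$. Modulo $I$, the element $\delta$ is a nonzero constant. Cramer's rule gives
\begin{equation}\label{EqCramer}
\delta X=\sum_{i,j}\delta_{ij}\tr(\rho(\gamma_j)X)\,\rho(\gamma_i)\qquad(X\in M_n(\cR)).
\end{equation}
Thus $\delta^rH_D$ lies in the span of the $(\Gamma^0)^{2r}$-translates of $\crt(C_D)$. This proves injectivity.

By \eqref{EqCramer} there is a trace-preserving algebra isomorphism $M_n(\cR/I\cR)\cong\End\sigma\otimes\cR/I\cR$ which takes $\rho(\gamma)$ to $\sigma(\gamma)$ for $\gamma\in\Gamma^0$. For $\gamma\in\Gamma$, the element $\rho(\gamma)\sigma(\gamma)^{-1}$ then commutes with $\End\sigma$. It therefore equals $\tau^{\deg\gamma}$ for an invariant unit $\tau$. The central Hecke operator $\det\rho(\Fr_v)$ has finite order on $C_D$, because we have divided by $\Xi$. So a power of $\tau$ acts on $C_D/IC_D$ by a nonzero scalar. Consequently $\phi_\lambda$ is a finite sum of Hecke eigenfunctions, each with the eigenvalues of some $\sigma\otimes\alpha^{\deg}$.

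These eigenfunctions are automorphic forms. They are cuspidal: a nonzero constant term would give a cuspidal representation of a proper Levi subgroup with the same eigenvalues, and then \cite{LLa} would make $\sigma$ reducible. We conclude by strong multiplicity one.
\end{proof}

\subsection{Explicit presentations of shtuka spaces}

Let $\Sht_D^\circ\subset\Sht_{n,D}^{2r}$ be the open substack where every $\cF_j$ is fiberwise trivial. Put
\[
G_D=\{g\in\GL_n(\OO_D): g(\infty)=1\},
\]
a connected algebraic group over $\F_q$. The level structure at $\infty$ trivializes each $\cF_j$. The modification $\cF_j\dashrightarrow\cF_{j-1}$ is then the identity at $\infty$ and on the hyperplane $H^0(\cF'_j)$. Hence it has the form
\[
f_j=1+\frac{v_jv_j^*}{z-y_j},\qquad x_j=y_j-v_j^*v_j,\qquad \det f_j=\frac{z-x_j}{z-y_j}.
\]
Here $v_j$ is a column vector and $v_j^*$ is a nonzero row vector, taken up to $(cv_j,c^{-1}v_j^*)$. Therefore $\Sht_D^\circ$ is the scheme
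\begin{equation}\label{EqSht}
\Sht_D^\circ=\{(f_1,\dots,f_r,g): g\in G_D,\ \Fr g=gf_1\cdots f_r\}.
\end{equation}
Over the diagonal, the subvariety in (b) attached to $g\in G_D(\F_q)$ is given by $v_1=\dots=v_r=0$. We call it $\Pi_g$. The trivial bundle with level structure $g$ is the adelic coset of $g^{-1}$.

Put $\cS_D=h_c((\Sht^\circ_D)_\eta)\tw{r(n-1)}$. We say that a morphism of motives over $\eta$ \emph{sees} $\Sigma$ if $\Sigma$ is a constituent of the image of its realization on $H^0$. It is convenient to treat the two kinds of legs separately.

\begin{defn}
Let $M,M'$ be good motives on $\A^1$, and let $Q=(M\boxtimes M')^{\boxtimes r}$. The triple $(M,M',\sigma)$ is \emph{modular} if some morphism $\cS_D\to Q_\eta\tw j$ sees $\Sigma$.
\end{defn}

We may always enlarge $D$, since $\cS_D$ is a summand of $\cS_{D'}$ for $D'\geq D$. Over $\eta$ we have $v_j\neq0$, so inverse transposition is an automorphism of \eqref{EqSht} exchanging $x_j$ with $y_j$. Hence $(M,M',\sigma)$ is modular if and only if $(M',M,\sigma^\vee)$ is.

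\section{Duality between shtukas of different ranks}

We now introduce a class of exponential motives which is closed under the Fourier transform. We show that these motives are pieces of shtuka spaces, and that there are enough of them to detect modularity.

\subsection{Systems}

\begin{defn}
A \emph{system} of size $(n,m)$ is a tuple $\fs=(A,a,a^*,B,b,b^*,d)$ over $\F_q$. Here $A$ is an $n\times n$ matrix, and $a$ and $a^*$ are a column and a row of length $n$. Similarly $B$, $b$ and $b^*$ have size $m$, and $d$ is a scalar. The system is \emph{regular} if the determinant of
\[
\mathsf B(y)=\begin{pmatrix}B-y&b\\ b^*&d\end{pmatrix}
\]
is not identically zero.
\end{defn}

Consider the following variables: $m\times n$ matrices $F_0,\dots,F_r$; triples $(v_j,v_j^*,y_j)$ as above; columns $u_j$ of length $m$; and scalars $\nu_j$. Impose the equations
\begin{gather}
F_j=F_{j-1}+u_jv_j^*,\qquad F_r=\Fr F_0,\label{EqStep}\\
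F_{j-1}v_j=(B-y_j)u_j+b\nu_j,\qquad a^*v_j=b^*u_j+d\nu_j.\label{EqLinear}
\end{gather}
The group $\Gm^r$ acts freely, with weight $1$ on $v_j,u_j,\nu_j$ and weight $-1$ on $v_j^*$. Let $S_\fs$ be the quotient. It maps to $\A^{2r}$ by $x_j=y_j-v_j^*v_j$ and $y_j$. Define a motive on $\A^{2r}$ by
\[
\cS_\fs=h_c(S_\fs,\cL(\Omega_\fs))\tw{r(n-1)},\qquad \Omega_\fs=\sum_jv_j^*(Av_j+a\nu_j).
\]
Let $\tilde S\to S_\fs$ be the Artin--Schreier cover obtained by adjoining an $n\times n$ matrix $X$ and a row $F^\sharp$ with
\[
\Fr X-X=\sum_jv_jv_j^*,\qquad \Fr F^\sharp-F^\sharp=\sum_j\nu_jv_j^*.
\]
Neither $S_\fs$ nor $\tilde S$ depends on $(A,a)$. Decomposing under the covering group gives
\begin{equation}\label{EqModes}
h_c(\tilde S)\tw{r(n-1)}=\bigoplus_{A,a}\cS_{(A,a,a^*,B,b,b^*,d)}.
\end{equation}

\begin{lm}\label{LemCover}
Let $\fs$ be regular of size $(n,m)$, and let $S'\subset(S_\fs)_\eta$ be open. Let $M,M'$ be good motives and $Q=(M\boxtimes M')^{\boxtimes r}$. If a morphism $h_c(S',\cL(\Omega_\fs))\tw{r(n-1)}\to Q_\eta\tw j$ sees $\Sigma$, then $(M,M',\sigma)$ is modular.
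\end{lm}

\begin{proof}
Write $\mathsf B(y)=\mathsf B_0-y\mathsf E$, and put $\Phi=\binom{F}{F^\sharp}$ and $C=\binom{0}{a^*}$. Over $\eta$ we can solve \eqref{EqLinear}. One step of the chain then changes $(\Phi,X)$ by
\[
\Phi\mapsto\Phi+\mathsf B(y)^{-1}(C+\mathsf E\Phi)vv^*,\qquad X\mapsto X+vv^*.
\]
We claim that this is the effect of $f=1+vv^*/(z-y)$ under a right action of some $G_D$, defined over $\F_q$, on the affine space $\mathcal B$ of pairs $(\Phi,X)$.

Put $\varpi=1/z$. On $X$, we let $g$ act by adding the coefficient of $\varpi$ in $g$. For $\Phi$ we use the Weierstrass form of a regular pencil. After changing bases over $\F_q$ in source and target, we have $\mathsf B_0=\diag(B_1,1)$ and $\mathsf E=\diag(1,B_2)$ on $\Lambda_1\oplus\Lambda_2$, with $B_2$ nilpotent. The step becomes
\begin{align*}
\Phi_1&\mapsto\Phi_1+(B_1-y)^{-1}(C_1+\Phi_1)vv^*,\\
\Phi_2&\mapsto\Phi_2+(1-yB_2)^{-1}(C_2+B_2\Phi_2)vv^*.
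\end{align*}
Let $z$ act on $\Lambda_1$ by $B_1$, and let $\varpi$ act on $\Lambda_2\oplus\Lambda_2$ by $(c,c')\mapsto(0,c+B_2c')$. The sum of these is an $\OO_D$-module for large $D$. Regard $(C_1+\Phi_1,C_2,\Phi_2)$ as a row of length $n$ with entries in this module. Since $1/(z-y)=\varpi/(1-y\varpi)$, the step is right multiplication by $f$. Right multiplication by $G_D$ leaves the component $C_2$ unchanged, which proves the claim.

Thus $\tilde S_\eta$ classifies $(f_1,\dots,f_r,\beta)$ with $\beta\in\mathcal B$ and $\Fr\beta=\beta\cdot f_1\cdots f_r$. By \eqref{EqSht} and Lang's theorem, the map $(\beta_0,g)\mapsto\beta_0\cdot g$ makes $\mathcal B(\F_q)\times(\Sht_D^\circ)_\eta$ a $G_D(\F_q)$-torsor over $\tilde S_\eta$. So $h_c(S',\cL(\Omega_\fs))$ is a summand of a finite sum of motives $h_c(V_i)$, with $V_i$ open in $(\Sht^\circ_D)_\eta$. The induced morphism from one of these sees $\Sigma$, and it extends to $\cS_D$ by Zariski closure.
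\end{proof}

\subsection{The dual system}

The \emph{dual} of a system $\fs$ of size $(n,m)$ is the system of size $(m,n)$ given by
\[
\hat\fs=(\tp B,\,-\tp b^*,\,-\tp b,\ \tp A,\ \tp a^*,\ \tp a,\,-d).
\]
It is regular if and only if
\begin{equation}\label{EqDualReg}
d+a^*(A-s)^{-1}a\neq0\quad\text{in }\F_q(s).
\end{equation}
Let $\FT$ be the Fourier transform on $\A^{2r}$ with kernel $\cL(\sum_j(s_jx_j-t_jy_j))$. We use hats for the variables of $\hat\fs$, and identify its legs with the dual coordinates by $(\hat x_j,\hat y_j)=(t_j,s_j)$.

\begin{thm}\label{ThmDuality}
Let $\fs$ have size $(n,m)$ with $m\geq1$. There is an open subset $S'\subset(S_{\hat\fs})_\eta$ and an isomorphism
\[
(\FT\cS_\fs)_\eta\tw r\cong h_c(S',\cL(\Omega_{\hat\fs}))\tw{r(m-1)}.
\]
\end{thm}

\begin{proof}
Introduce rows $u_j^*$ of length $m$ and scalars $\nu_j^*$, of weight $-1$. Let $V$ be the quotient by $\Gm^r$ of the space of all the variables, including $s_j$ and $t_j$, subject only to \eqref{EqStep} and $v_j^*\neq0$. The variables $v_j,\nu_j,y_j,u_j^*,\nu_j^*$ are coordinates on the fibers of a vector bundle. Let $\Omega$ be the sum over $j$ of
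\begin{multline*}
v^*(Av+a\nu)+u^*\bigl(Fv-(B-y)u-b\nu\bigr)\\
+\nu^*(a^*v-b^*u-d\nu)+s(y-v^*v)-ty,
\end{multline*}
where $F=F_{j-1}$ and the other variables carry the index $j$. We compute $h_c(V,\cL(\Omega))$ over the $(s,t)$-space in two ways, using \eqref{EqLagrange}.

Summing first over $(u^*,\nu^*)$ imposes \eqref{EqLinear}. The result is $\FT\cS_\fs\tw{-r(n-1)-r(m+1)}$.

The function $\Omega$ is also affine in $(v,\nu,y)$. Summing first over these variables contributes the twist $\tw{-r(n+2)}$ and imposes
\[
v^*(A-s)+u^*F+\nu^*a^*=0,\qquad v^*a-u^*b-d\nu^*=0,\qquad t=s+u^*u.
\]
What remains of $\Omega$ is the sum of the terms $-u^*Bu-\nu^*b^*u$. Now put
\[
\hat F=\tp F,\quad \hat v=-\tp u^*,\quad \hat v^*=\tp u,\quad \hat u=\tp v^*,\quad \hat\nu=\nu^*,\quad\hat y=s.
\]
The first two equations become \eqref{EqLinear} for $\hat\fs$, and the third says $\hat x=t$. The equations \eqref{EqStep} keep their form, and the remaining function is $\Omega_{\hat\fs}$. Over $\eta$ we have $s_j\neq t_j$, which forces $\hat v_j^*\neq0$. So we obtain the open subset $S'$ of $(S_{\hat\fs})_\eta$ where all $\hat u_j\neq0$. Comparing twists gives the theorem.
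\end{proof}

\subsection{A Whittaker vector at infinity}

Fix $\Ql\cong\mathbf C$. Let $\Psi$ be the character of $\mathbb A_K/K$ defined by $\psi$ and $dz$. It is unramified at the finite places. In this subsection $\OO=\F_q[[\varpi]]$ and $\fp=\varpi\OO$. The component $\Psi_\infty$ is trivial on $\fp^2$ but not on $\fp$. Put $\mathsf K_n(i)=1+\varpi^iM_n(\OO)$, and let $\mathsf N_n$ be the upper unipotent group.

The following lemma adapts the method by which Jacquet, Piatetski-Shapiro and Shalika construct the essential vector \cite{JPS81}.

\begin{lm}\label{LemWhit}
Let $\pi$ be an irreducible generic representation of $\GL_n(K_\infty)$ whose Langlands parameter has slopes $\lambda_i$. Define $\mu$ as in \eqref{EqRank}. Let $J\subset\mathsf K_n(1)$ consist of the matrices with last row congruent to $(0,\dots,0,1)$ modulo $\fp^{\mu+2}$. There are a $\Psi_\infty$-Whittaker function $W$ for $\pi$ and a matrix $A_0\in M_n(\F_q)$ such that $W(1)=1$ and
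\[
W(gk)=\Psi_\infty(\tr A_0(k-1))\,W(g)\qquad(k\in J).
\]
Moreover $A_0$ has ones on the subdiagonal and zeros below it.
\end{lm}

\begin{proof}
The central character has slope at most $\max\lambda_i\leq\mu+1$, so it is trivial on $1+\fp^{\mu+2}$. This settles $n=1$, and we assume $n\geq2$.

Let $A'$ be the companion matrix, with ones on the subdiagonal, of an irreducible polynomial of degree $n-1$ over $\F_q$. Put
\[
A_0=\begin{pmatrix}A'&0\\ 0\ \cdots\ 0\ 1&0\end{pmatrix},\qquad\theta(k)=\Psi_\infty(\tr A_0(k-1)).
\]
Then $\theta$ is a character of $\mathsf K_n(1)/\mathsf K_n(2)$ which agrees with the Whittaker character on $\mathsf N_n\cap\mathsf K_n(1)$.

Embed $\GL_{n-1}$ in the upper left corner. Restriction to $\GL_{n-1}$ is injective on the Whittaker model, and its image contains all smooth Whittaker functions with compact support modulo $\mathsf N_{n-1}$ \cite{BZ}. Choose $W$ with restriction supported on $\mathsf N_{n-1}\mathsf K_{n-1}(1)$ and equal to $\theta$ on $\mathsf K_{n-1}(1)$. For a column $x$, let $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. If $h\in\GL_{n-1}$ has last row $h_{n-1}$, then
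\begin{equation}\label{EqKirillov}
W(hu(x))=\Psi_\infty(h_{n-1}x)W(h).
\end{equation}
By injectivity, $W$ transforms by $\theta$ under $\mathsf K_{n-1}(1)$ and under the $u(x)$ with entries of $x$ in $\fp$. The group $J$ is generated by these elements, the scalars in $1+\fp^{\mu+2}$, and the $\tp u(x)$ with entries of $x$ in $\fp^{\mu+2}$. It remains to treat the last type.

Put $\tilde W(g)=W(w_n\tp g^{-1})$, with $w_n$ the long Weyl element. We apply \eqref{EqKirillov} and injectivity to $\tilde W$. It is then enough to prove that, for $h\in\GL_{n-1}$,
\begin{equation}\label{EqSupport}
\tilde W(h)\neq0\quad\Longrightarrow\quad\|h_{n-1}\|\leq q^\mu.
\end{equation}

Suppose that $\tilde W(tk)\neq0$, with $t=\diag(t_i)$ and $k\in\GL_{n-1}(\OO)$. Put $A''=k\,\tp A'k^{-1}$. Compare the left and right transformation laws of $\tilde W(tuk)$ for $u\in\mathsf N_{n-1}\cap\mathsf K_{n-1}(1)$. This gives
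\[
A''_{ji}\equiv0\quad(j>i+1),\qquad A''_{i+1,i}\equiv t_i/t_{i+1}\pmod\fp.
\]
The reduction of $A''$ has no nontrivial invariant subspace, so the $A''_{i+1,i}$ are units. Hence all $|t_i|$ are equal. On the support of $\tilde W$ we therefore have $\|h_{n-1}\|^{n-1}=|\det h|$, and the part of the support with given $|\det h|$ is compact modulo $\mathsf N_{n-1}$.

To bound $|\det h|$, let $\tau$ be an irreducible generic representation of $\GL_{n-1}(K_\infty)$, with a $\Psi_\infty^{-1}$-Whittaker function $W'$. The local functional equation \cite{JPS83} reads
\[
\int\tilde W(h)\tilde W'(h)|\det h|^{\frac12-s}dh=\pm\gamma(s,\pi\times\tau,\Psi_\infty)\int W(h)W'(h)|\det h|^{s-\frac12}dh,
\]
with both integrals over $\mathsf N_{n-1}\backslash\GL_{n-1}$. The integral on the right is independent of $s$. It vanishes unless $\tau$ has a $\mathsf K_{n-1}(2)$-fixed vector. In that case $\tau$ has depth at most one, so its parameter has slopes at most one \cite{ABPS}. The gamma factor is that of the tensor product of the parameters \cite{LRS}. Since $dz$ has a double pole at $\infty$, its degree as a rational function of $q^{-s}$ (numerator minus denominator) is
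\[
\Sw(\pi\times\tau)-n(n-1)\leq(n-1)\sum_i\max(\lambda_i,1)-n(n-1)=(n-1)\mu.
\]
So for $l>(n-1)\mu$, the integral of $\tilde W\tilde W'$ over $|\det h|=q^l$ vanishes for every $\tau$ and $W'$. By the completeness of Whittaker functions \cite[\S3]{JPS81}, $\tilde W$ vanishes on this set. This proves \eqref{EqSupport}.
\end{proof}

\subsection{The system attached to a Galois representation}

\begin{prop}\label{PropSystem}
Let $T$ be smooth over $\eta$, and let $Q_\eta$ be a summand of $h(T)$. Suppose that a cycle $Z$ on $(\Sht^{2r}_{n,D})_\eta\times T$ induces a map $H_D\to H^0(Q_\eta\tw j)$ whose image has $\Sigma$ as a constituent. Put $m=\dim\hat\sigma$. Then there are a system $\fs$ of size $(n,m)$, with $\fs$ and $\hat\fs$ both regular, and a morphism $(\cS_\fs)_\eta\to Q_\eta\tw j$ which sees $\Sigma$.
\end{prop}

\begin{proof}
\emph{Step 1: choice of a cusp form.} The space $H_D$ has weights $\leq0$, and $H^0(Q_\eta\tw j)$ has weights $\geq0$. The image is therefore pure, and so geometrically semisimple \cite[3.4.1]{De}. Projecting it to $\Sigma$ gives a nonzero $\lambda_0\in\cT_\sigma$. By Proposition \ref{PropCoh}, the translates of $\phi_{\lambda_0}$ span a space containing a cuspidal representation $\pi$. By local-global compatibility \cite{LLa}, $\pi$ has the same conductor and slopes as $\sigma$.

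Let $\phi\in\pi$ be the form whose Whittaker function is given by Lemma \ref{LemWhit} at $\infty$ and by the essential vector at each finite place. The latter is nonzero at $1$, and is fixed by the integral invertible matrices with last row $(0,\dots,0,1)$ modulo $N_f$ \cite{JPS81,Ma}. We have $\phi=\phi_\lambda$, where $\lambda$ is a linear combination of translates of $\lambda_0$. We enlarge $D$ as needed.

Since
\[
\mathbb A_K=K\oplus\Bigl(\varpi\OO_\infty\times\prod_{v\neq\infty}\OO_v\Bigr),
\]
the Whittaker integral of $\phi$ at $1$ may be taken over a subset of $\mathsf K_n(1)\times\prod_{v\neq\infty}\GL_n(\OO_v)$. This integral is nonzero. Hence the function $\varphi(g)=\phi(g^{-1})$ on $G_D(\F_q)$ is nonzero.

Put $a^*=(0,\dots,0,1)$, and let $X(g)$ be the coefficient of $\varpi$ in $g$. For $e=\mu+2$, the value $\varphi(g)$ depends only on $X(g)$ and on the row $a^*g$ modulo $N_f+e\infty$. Let $e\geq2$ now be the least integer with this property. By \eqref{EqRank} we can choose a polynomial multiple $N'$ of $N_f$ with $\deg N'+e-2=m$. We take $D\geq N'+e\infty$.

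\emph{Step 2: the data $B,b,b^*,d$.} Consider the $m$-dimensional space
\[
\Lambda=\F_q[z]/(N')\oplus\operatorname{span}(\varpi,\dots,\varpi^{e-2}).
\]
Let $B$ be multiplication by $z$, except that $B\varpi=0$. If $e>2$, let $b=\varpi^{e-2}$, let $b^*$ be the coefficient of $\varpi$, and let $d=0$. If $e=2$, let $b=0$, $b^*=0$ and $d=1$. In both cases $\det\mathsf B(y)$ is a nonzero constant multiple of $N'(y)$.

Modulo $N'+e\infty$, write
\[
a^*g=a^*\cdot1_\infty+F+\varpi^{e-1}F^\sharp,\qquad\frac{a^*gv}{z-y}=u+\varpi^{e-1}\nu.
\]
Here $1_\infty$ is the unit of $\F_q[\varpi]/(\varpi^e)$, and $u$ and the entries of the row $F$ lie in $\Lambda$. Multiplying the second formula by $z-y$ gives \eqref{EqLinear}. Replacing $g$ by $g(1+vv^*/(z-y))$ adds $uv^*$ to $F$, adds $\nu v^*$ to $F^\sharp$, and adds $vv^*$ to $X$. So $g\mapsto(F,F^\sharp,X)$ defines a finite \'etale morphism $o\colon\Sht_D^\circ\to\tilde S$ over $U^{2r}$.

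\emph{Step 3: the data $A,a$.} The function $\varphi$ is constant on the fibers of $g\mapsto(F,F^\sharp,X)$. Let $\bar\varphi\neq0$ be its sum over the fibers, a function of $\F_q$-rational triples. Expand $\bar\varphi$ in the characters $\psi(\tr AX+F^\sharp a)$.

If $X_0$ has last row zero, left multiplication by $1+\varpi X_0\in J$ adds $X_0$ to $X$ and fixes $F$ and $F^\sharp$. By Lemma \ref{LemWhit}, every $A$ which occurs in $\bar\varphi$ agrees with $\pm A_0$ outside its last column. Hence $A$ has nonzero subdiagonal entries and zeros below them. It follows that the rows $a^*A^i$ span $\F_q^n$.

If $e=2$, then $d=1$, and every $(A,a)$ satisfies \eqref{EqDualReg}. If $e>2$, the minimality of $e$ shows that $\bar\varphi$ depends on $F^\sharp$. Some $(A,a)$ with $a\neq0$ therefore occurs. Since the $a^*A^i$ span, it satisfies \eqref{EqDualReg}. In both cases, the pair $(-A,-a)$ satisfies \eqref{EqDualReg} as well.

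\emph{Step 4: nonvanishing.} Pullback by $o$, extension by zero and $\lambda$ define a morphism of sheaves on $U^{2r}_{\overline\F_q}$, from the middle compactly supported cohomology of $\tilde S$ to $\Sigma$. Work over a point of the diagonal. Each rational triple $\beta=(F,F^\sharp,X)$ gives a copy of $(\PP^{n-1})^r$ in $\tilde S$, defined by $v_j=0$. Its preimage under $o$ is the union of the $\Pi_g$ with $g\mapsto\beta$. By fact (b), its class is sent to $\bar\varphi(\beta)\,1^{\otimes r}$, up to a fixed nonzero scalar.

The covering group of $\tilde S$ permutes these subvarieties by translating $(F^\sharp,X)$. So our morphism is nonzero on the summand of \eqref{EqModes} indexed by one of the pairs $\pm(A,a)$ of Step 3. Let $\fs$ be the resulting system. Since $\Sigma$ is lisse, the morphism remains nonzero on this summand at the generic point.

The same is then true for one of the translates of $\lambda_0$ that make up $\lambda$. That translate factors through the map induced by the corresponding Hecke translate of $Z$. Restricting this cycle to $(\Sht_D^\circ)_\eta\times T$ gives the required morphism.
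\end{proof}

\section{Verification of modularity}

In this section we prove the theorems of the introduction. We first observe that $(Y,\sigma)$ is $2r$-modular if and only if the triple $(h(\cY),h(\cY),\sigma)$ is modular. One direction is Proposition \ref{PropSystem} followed by Lemma \ref{LemCover}. The other is \eqref{EqChow} followed by Zariski closure. The coefficients of the cycle do not matter: if a linear combination of cycles sees $\Sigma$, then one of its terms does.

\subsection{Fourier transforms, twists and convolutions}

\begin{prop}\label{PropFT}
If $(M,M',\sigma)$ is modular and $\hat\sigma\neq0$, then $(\FT_\psi M,\FT_{\psi^{-1}}M',\hat\sigma)$ is modular.
\end{prop}

\begin{proof}
Let $Q=(M\boxtimes M')^{\boxtimes r}$. By \eqref{EqChow} and Zariski closure, Proposition \ref{PropSystem} applies. It gives a system $\fs$ of size $(n,m)$ and a morphism over $\eta$ which sees $\Sigma$. Since $Q$ is good and $\cS_\fs$ is a summand of \eqref{EqModes}, this extends to a morphism $\alpha\colon\cS_\fs\to Q\tw j$ on $\A^{2r}$.

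Pass to $\ell$-adic realizations over $\overline\F_q$. The image of ${}^pH^{2r}(\alpha)$ is a perverse sheaf whose generic fiber has $\Sigma$ as a constituent. So the middle extension of $\Sigma$ is one of its constituents. This middle extension is the external product of those of the factors $\sigma$ and $\sigma^\vee$.

The functor $\FT\tw r$ is an equivalence, exact for the perverse $t$-structure and compatible with external products \cite{Lau}. It follows that $(\FT\alpha)_\eta\tw r$ sees the external product with $\hat\sigma$ at the $s_j$ and $\hat\sigma^\vee$ at the $t_j$.

The target of this morphism is a twist of $(\FT_\psi M\boxtimes\FT_{\psi^{-1}}M')^{\boxtimes r}$, and its source is described by Theorem \ref{ThmDuality}. Apply Lemma \ref{LemCover} to the regular system $\hat\fs$, whose first size is $m=\dim\hat\sigma$. We find that $(\FT_{\psi^{-1}}M',\FT_\psi M,\hat\sigma^\vee)$ is modular. Now exchange the two kinds of legs.
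\end{proof}

\begin{prop}\label{PropTwist}
Let $(M,M',\sigma)$ be modular. Let $\cK$ be the Artin motive of a character $\chi$ of finite order, on an open subset $\iota\colon U'\hookrightarrow\A^1$. Then $(\iota_*(\iota^*M\otimes\cK),\iota_*(\iota^*M'\otimes\cK^{-1}),\sigma\otimes\chi)$ is modular.
\end{prop}

\begin{proof}
The two new motives are good. On \eqref{EqSht} we have
\[
\frac{\Fr\det g}{\det g}=\prod_j\frac{z-x_j}{z-y_j}.
\]
The group $\{c\in\OO_D^\times:c(\infty)=1\}$ is the generalized Jacobian of modulus $D$. Up to inversion, the right side is the class of $\sum_j(x_j-y_j)$ in it. By geometric class field theory, $(\cK\boxtimes\cK^{-1})^{\boxtimes r}$ is pulled back from a character of the Lang isogeny when $D$ is large. It is therefore trivial on $\Sht_D^\circ$, and
\[
\cS_D\otimes(\cK\boxtimes\cK^{-1})^{\boxtimes r}\cong\cS_D.
\]
Tensor the given morphism with $(\cK\boxtimes\cK^{-1})^{\boxtimes r}$.
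\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Take $M=M'=h(\cY)$. Parts (1) and (2) follow from Propositions \ref{PropFT} and \ref{PropTwist}, because the resulting motives are generically summands of $h(\hat Y)$ and of $h(Y\times\Spec K_\chi)$, respectively.

For (3), let $\iota\colon\Gm\hookrightarrow\A^1$, let $\cK_\chi$ be the Kummer motive, and put $\mathfrak g_{\psi,\chi}=h_c(\Gm,\cK_\chi\otimes\cL(z))$. A change of variables gives $\FT_\psi(\iota_!\cK_\chi)\cong\iota_!\cK_\chi^{-1}\otimes\mathfrak g_{\psi,\chi}$. Fourier inversion then gives $\mathfrak g_{\psi,\chi}\otimes\mathfrak g_{\psi^{-1},\chi^{-1}}\cong\mathbf 1\tw{-1}$.

Put $M^\chi=\mathrm{add}_*(M\boxtimes\iota_*\cK_\chi)$. The Fourier transform turns $!$-convolution into tensor product. The Verdier dual of this statement gives, up to a twist $\tw{\cdot}$,
\[
\FT_\psi M^\chi\cong\iota_*(\iota^*\FT_\psi M\otimes\cK_\chi^{-1})\otimes\mathfrak g_{\psi,\chi}.
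\]
Apply Proposition \ref{PropFT}, then Proposition \ref{PropTwist} with $\cK_\chi^{-1}$, then Proposition \ref{PropFT} with $\psi^{-1}$. The two Gauss sum motives cancel in the external product, so $(M^\chi,M^{\chi^{-1}},\MC_\chi\sigma)$ is modular. Both motives $M^{\chi^{\pm1}}$ are generically summands of $h(Y^\chi)$.
\end{proof}

\subsection{Descent to level $\Gamma_0(N)$}

Here $\Gamma_0(N)$ is the group of integral invertible matrices with last row $(0,\dots,0,*)$ modulo $N$.

\begin{prop}\label{PropLevel}
Let $C/K$ be a smooth projective curve such that $\sigma=H^1(C)$ is geometrically irreducible, of conductor $N$. Suppose that $(C,\sigma)$ is $2r$-modular, where the cycle may be defined over a constant field extension of $\eta$. Then $\cT_\sigma$ is spanned by maps induced by cycles over $\eta$. Moreover, one such cycle lives on the stack of $\PGL_n$-shtukas of level $\Gamma_0(N)$ and induces a surjection onto $H^1(C)^{\boxtimes2r}$.
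\end{prop}

\begin{proof}
We have $\Sigma=H^1(C)^{\boxtimes2r}(r)$, and $\Sigma$ occurs in no other K\"unneth component of $H^*(C^{2r})$. The maps induced by cycles therefore span a nonzero subrepresentation of $\cT_\sigma$. It is stable under multiplication by functions of $\deg\cF_0$, since a cycle can be restricted to the components of a given degree. The cuspidal representations in Proposition \ref{PropCoh} are pairwise nonisomorphic, and they are twists of one another by such functions. So this subrepresentation is all of $\cT_\sigma$, and it maps onto their sum.

The vectors $\crt(h)$ and $1^{\otimes r}$ are fixed by the diagonal action of $\Gamma$. A Galois conjugate of $\lambda\in\cT_\sigma$ thus has the same function $\phi_\lambda$, and so equals $\lambda$. Hence we may replace each cycle by its trace to $\eta$.

Since $\sigma(1/2)$ is symplectic, one of our cuspidal representations has trivial central character. Its newform is fixed by $\mathbb A_K^\times\Gamma_0(N)$, and so is the corresponding $\lambda$. Averaging a cycle which induces $\lambda$, we descend it to the quotient stack. One of its irreducible components induces a nonzero map to $\Sigma$, which is surjective because $\Sigma$ is irreducible.
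\end{proof}

\subsection{Elliptic curves with conductor of degree 4}

The pair $(\Spec K,\mathbf 1)$ is $2r$-modular for every $r$, since for $n=1$ and $D=\infty$ the generic fiber of \eqref{EqSht} is $\eta$. By Theorem \ref{ThmMain}(2), the same holds for every pair $(\Spec K_\chi,\chi)$.

\begin{proof}[Proof of Theorem \ref{ThmElliptic}]
The representation $\sigma=H^1(E)$ is geometrically irreducible because $E$ is nonisotrivial. By Theorem \ref{ThmMain} it suffices to treat the pair $(E,\sigma)$. If $E$ is tame, pull back the cycle of Theorem \ref{ThmLW} to $\Sht_{2,D}^2$.

Suppose that $E$ has a wild fiber. Its conductor exponent is at least 3, so it lies over a rational point, which we move to $\infty$. Then $N=4\infty$, or we may arrange that $N=(0)+3\infty$. The two slopes at $\infty$ are equal, because $\det\sigma$ is unramified. In the first case they equal $1$, and \eqref{EqRank} gives $\hat\sigma=0$. By Fourier inversion this is impossible for an irreducible $\sigma$ of rank two. So $N=(0)+3\infty$, the slopes equal $1/2$, and $\hat\sigma$ has rank one.

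Geometrically, $\hat\sigma$ is then a character $\chi$ of finite order. Apply Theorem \ref{ThmMain}(1) to $(\Spec K_\chi,\chi)$, and then the automorphism $z\mapsto-z$. We obtain a smooth curve $Y/K$ such that $(Y,\sigma)$ is $2r$-modular for every $r$.

It remains to pass from $Y$ to $E$. A purely inseparable extension of $K$ changes neither rational Chow groups nor cohomology, so we may assume that $Y$ has a smooth completion $C$. Taking the closure of the cycle shows that $(C,\sigma)$ is $2r$-modular. The geometric $\sigma$-isotypic summand of $H^1(C)$ is $\sigma\otimes V$, where $V$ is a representation of $\Gal(\overline\F_q/\F_q)$.

At $z=0$ the curve $E$ has multiplicative reduction. For any abelian variety, the decomposition group acts through a finite quotient on the image of the monodromy operator in $H^1$. Applying this to $E$ and to the Jacobian of $C$, we see that Frobenius has finite order on $V$. We now use the isogeny theorem \cite{Za} over a constant field extension. It gives correspondences from $C$ to $E$ which are jointly injective on $\sigma\otimes V$. Composing our cycle with a suitable product of them gives a nonzero map to $H^1(E)^{\boxtimes2r}$. Proposition \ref{PropLevel} completes the proof.
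\end{proof}

\subsection{Hyperelliptic curves and rigid local systems}

\begin{proof}[Proof of Theorem \ref{ThmRigid}]
(1) Let $\chi_f$ be the character of $K(\sqrt f)/K$, and let $\chi$ be the quadratic character of $\F_q^\times$. Then $H^1(C)\cong\MC_\chi\chi_f$ \cite[\S\S2.8, 2.10]{Ka96}. In particular $H^1(C)$ is geometrically irreducible.

Apply Theorem \ref{ThmMain}(3) to $(\Spec K(\sqrt f),\chi_f)$. The resulting variety is an open subset of the smooth projective curve $\tilde C$ with equations $y_1^2=f(x)$ and $y_2^2=z-x$. The representation $H^1(\tilde C)$ is the sum of $H^1(C)$ and a geometrically trivial representation. Take the closure of the cycle, and push it forward along $\tilde C\to C$. This shows that $(C,H^1(C))$ is $2r$-modular. Now apply Proposition \ref{PropLevel}.

(2) By \cite[Theorem 5.2.1]{Ka96}, the geometric representation $\sigma$ is obtained from the trivial one by finitely many tame twists and middle convolutions. The local monodromies of $\sigma$ are quasi-unipotent, so all the characters involved have finite order. They are therefore defined over a finite extension of $\F_q$. Over this extension, apply Theorem \ref{ThmMain} at each step, starting from $(\Spec K,\mathbf 1)$.
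\end{proof}

\begin{rmk}
If the algorithm uses $h$ convolutions, then $Y$ is an abelian cover of the complement in $\A^h$ of finitely many hyperplanes $z_i=c$ and $z_i=z_{i+1}$, where $z_{h+1}=z$; compare \cite[Chapter 8]{Ka96}. Wild ramification is no obstacle to the argument. For example, Kloosterman sheaves and irreducible hypergeometric sheaves attached to characters of $\F_q^\times$ are obtained from rank one by twists, inversions and Fourier transforms \cite[Chapter 8]{Ka90}. The corresponding pairs are thus $2r$-modular for every $r$.
\end{rmk}

\end{document}
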